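\documentclass[10pt]{article}
\usepackage[left=1in,right=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}

\title{Long cycles in tough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chv\'atal (1973) conjectured that every sufficiently tough graph is Hamiltonian, and Broersma, van den Heuvel, Jung and Veldman (1993) raised the problem of how long a cycle a fixed toughness guarantees. The known lower bounds are logarithmic in the order $n$, however large the toughness is.
We prove that every $t$-tough graph with $t\ge1$ contains a cycle of length at least $n^{1-30/t^{1/4}}$. Thus the shortness exponent of $t$-tough graphs tends to $1$, and polylogarithmic toughness forces a cycle through almost all vertices.
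We also show that every toughness greater than $4$ forces a cycle of polynomial length, whereas there are $\frac32$-tough graphs whose cycles all have length $O(\log^2 n)$.
The proofs resemble a separation argument of Norin, Steiner, Thomass\'e and Wollan for two disjoint cycles, but work with a whole packing of cycles.
\end{abstract}

\section{Introduction}

Deleting $s\ge 1$ vertices from a Hamiltonian graph leaves at most $s$ components. In 1973, Chv\'atal~\cite{Chv} proposed that the converse holds up to a constant factor. A graph $G$ is \emph{$t$-tough} if every set $X$ of vertices for which $G-X$ has $k\ge2$ components satisfies $|X|\ge tk$. Chv\'atal's conjecture states that, for some constant $t_0$, every $t_0$-tough graph on at least three vertices is Hamiltonian. Bauer, Broersma and Veldman~\cite{BBV} showed that $t_0$ would have to be at least $9/4$. In the positive direction, constant toughness is known to give several weaker spanning structures, such as $2$-factors~\cite{EJKS} and closed walks visiting every vertex once or twice~\cite{EZ}. A minimum degree condition from~\cite{BBHV} implies that toughness $\sqrt{n/2}$ suffices for a Hamiltonian cycle in a graph of order $n$. The survey~\cite{BBS} describes the many further partial results.

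These spanning structures say little about the length of a single cycle. Let $\gamma(t,n)$ be the smallest circumference of a $2$-connected $t$-tough graph on $n$ vertices, and let
$$\sigma(t):=\liminf_{n\to\infty}\frac{\log\gamma(t,n)}{\log n}$$
be the corresponding \emph{shortness exponent}. The study of $\gamma(t,n)$ for fixed $t$ goes back to Broersma, van den Heuvel, Jung and Veldman~\cite{BHJV}. They proved a lower bound of order $\log n/\log\log n$, improved it to order $\log n$ for $3$-connected graphs, and showed that $\gamma(t,n)=O(\log n)$ for $t\le1$. A logarithmic lower bound for all $2$-connected $t$-tough graphs appears in recent work of Segal and Verstraete~\cite{SV}.

For $t>1$ this leaves an exponential gap. Chv\'atal's conjecture predicts $\gamma(t,n)=n$ for large $t$, but to our knowledge no lower bound of order larger than $\log n$ was known for any fixed $t$. In particular, it was open whether any constant toughness forces a cycle of polynomial length. We show that it does, and that $\sigma(t)\to1$ as $t\to\infty$.

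\begin{theorem}\label{thm:main}
\noindent\begin{enumerate}[(i)]
\item For $t\ge 1$, every $t$-tough graph on $n\ge3$ vertices contains a cycle of length at least
$$n^{1-30/t^{1/4}}.$$
\item For every $t>4$ there is $\alpha>0$ such that every $t$-tough graph on $n\ge3$ vertices contains a cycle of length at least $n^{\alpha}$.
\item For infinitely many $n$ there is a $\frac32$-tough graph on $n$ vertices with circumference $O(\log^2n)$.
\end{enumerate}
\end{theorem}

Part~(i) holds uniformly in $t$ and $n$, so it can also be applied when the toughness grows slowly with the order.

\begin{corollary}\label{cor:almost}
Let $0<\varepsilon<1$. Every graph on $n\ge3$ vertices that is $(30\varepsilon^{-1}\ln n)^4$-tough contains a cycle of length at least $(1-\varepsilon)n$.
\end{corollary}

These results do not prove Chv\'atal's conjecture, and they do not give a cycle of linear length for any fixed $t$. Parts~(ii) and~(iii) show that $\sigma(t)$ turns from zero to positive somewhere between $3/2$ and $4$. We do not determine where.

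Our approach is related to the work of Norin, Steiner, Thomass\'e and Wollan~\cite{NSTW} on hitting sets for longest paths and cycles. They observe that if many disjoint paths join a longest cycle to another cycle, then two of these paths land close together, and rerouting through them produces a longer cycle. By Menger's theorem, extremality therefore yields a small separator. They build hitting sets from such separators and apply them to vertex-transitive graphs. We use a similar argument on a whole packing of cycles and play the separator against toughness. Mader's theorem takes the place of Menger's, and the two close paths become a cyclic sequence of paths in which consecutive ones land close together.

Two further ideas have precedents in later work on vertex-transitive graphs. Ma and Zhao~\cite{MZ} repeatedly increase the minimum length of a packing by a factor $3/2$ while losing little of its total length, and we follow this scheme. Contracting short segments of a cycle to obtain a dense auxiliary graph is a device used by Buci\'c, Christoph, Pokrovskiy and Steiner~\cite{BCPS}.

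\paragraph*{Organization.} Section~\ref{sec:aux} collects the tools and states two lemmas that make the cycles of a packing longer, one for large toughness and one for toughness just above $4$. They are proved in Section~\ref{sec:links}. Section~\ref{sec:thm} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:almost}.

\paragraph*{Notation and Terminology.} Graphs are finite and simple unless we call them multigraphs. In a multigraph, two parallel edges form a cycle. The length $|C|$ of a path or cycle is its number of edges, and $c(G)$ denotes the circumference of $G$. ``Disjoint'' always means vertex-disjoint.

For real $L\ge3$, an \emph{$L$-packing} is a family of disjoint cycles, each of length at least $L$. We write $\mu(L)$ for the largest total length of an $L$-packing in the graph $G$ under consideration. The function $\mu$ is non-increasing, and $\mu(L)=0$ exactly when $L>c(G)$. A \emph{link} of a packing $\cC$ is a path that joins two different cycles of $\cC$ and has no internal vertex on any cycle of $\cC$.

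\section{Auxiliary statements}\label{sec:aux}

Our first lemma provides a packing to start from.

\begin{lemma}\label{lem:start}
Let $G$ be a non-complete $t$-tough graph on $n$ vertices and let $L\ge3$ be an integer. Then $\mu(L)\ge\left(1-\frac{L-1}{t+1}\right)n$.
\end{lemma}
\begin{proof}
A largest independent set $I$ has at least two vertices. Deleting its complement shows that $n-|I|\ge t|I|$, so $|I|\le n/(t+1)$. Now delete the vertices of an $L$-packing of total length $\mu(L)$. What remains has no cycle of length at least $L$, and hence no subgraph of minimum degree at least $L-1$. It is therefore $(L-1)$-colourable, which gives $n-\mu(L)\le (L-1)n/(t+1)$.
\end{proof}

To find links we use the following standard consequence of Mader's theorem on disjoint paths. It is also a special case of the main theorem of~\cite{CGGGLS}.

\begin{theorem}[Mader~\cite{Mad}]\label{thm:mader}
Let $S_1,\dots,S_N$ be disjoint sets of vertices of a graph. Let $k$ be the largest number of disjoint paths that have their ends in two different sets $S_i$ and have no internal vertex in $S_1\cup\dots\cup S_N$. Then some set of at most $2k$ vertices meets every path between two different sets $S_i$.
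\end{theorem}

In a tough graph, no small set separates many cycles from each other. Hence every packing has many disjoint links.

\begin{lemma}\label{lem:links}
Let $\cC$ be an $L$-packing in a $t$-tough graph $G$, let $\cA\subseteq\cC$, and put $N:=|\cA|$ and $\tau:=tL/(t+L)$.
\begin{enumerate}[(a)]
\item There are at least $\tau(N-1)/2$ disjoint links, each of which can be assigned an \emph{owner}, that is, a cycle of $\cA$ containing one of its ends, so that no cycle owns more than $\lceil\tau\rceil$ links.
\item If $|\cC|\ge2$, then there are at least $\tau N/4$ disjoint links, each with an end on a cycle of $\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For every $T\in\cA$, add to $G$ a set $S_T$ of $\lceil\tau\rceil$ new vertices, each adjacent to all of $V(T)$. Apply Theorem~\ref{thm:mader} to the sets $S_T$. We obtain $k$ disjoint paths and a set $X'$ with $|X'|\le 2k$.

Follow one of the paths from one of its ends, say in $S_T$. Its second vertex lies on $T$, and it later reaches a cycle of $\cC$ other than $T$. Take the first vertex at which this happens and the last vertex of $T$ before it. The subpath between them is a link, and we let $T$ own it. This gives $k$ disjoint links, of which each cycle owns at most $\lceil\tau\rceil$.

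It remains to bound $k$. Let $X:=X'\cap V(G)$. Let $a$ be the number of cycles $T\in\cA$ with $S_T\subseteq X'$, let $b$ be the number of other cycles $T\in \cA$ with $V(T)\subseteq X$, and let $s:=N-a-b$. Clearly $|X|\ge Lb$. Each of the remaining $s$ cycles $T$ has a vertex outside $X$, and this vertex has a neighbour in $S_T\setminus X'$. By the choice of $X'$, these $s$ vertices lie in different components of $G-X$. Toughness gives $|X|\ge t(s-1)$. Thus $b+s-1\le|X|/L+|X|/t=|X|/\tau$, and
$$2k\ge\tau a+|X|\ge\tau(a+b+s-1)=\tau(N-1).$$

(b) For $N\ge2$ this follows from (a), and for $N=0$ there is nothing to prove. Suppose that $\cA=\{T\}$, and let $T'$ be another cycle of $\cC$. A set meeting all paths from $T$ to $T'$ contains one of the two cycles or disconnects $G$. So it has at least $\min\{L,2t\}\ge\tau$ vertices. By Menger's theorem there are at least $\tau$ disjoint paths from $T$ to $T'$, and each contains a link with an end on $T$.
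\end{proof}

The next observation is well known.

\begin{lemma}\label{lem:three}
If two disjoint cycles $T,T'$ are joined by three disjoint paths with no internal vertex on $T\cup T'$, then the union of the cycles and the paths contains a cycle of length at least $\frac23(|T|+|T'|)$.
\end{lemma}
\begin{proof}
For each pair of the paths, form a cycle by adding the arcs of $T$ and of $T'$ that join their ends and contain the ends of the third path. Every edge of $T\cup T'$ lies in two of these three cycles.
\end{proof}

We also need weak forms of two classical theorems.

\begin{theorem}[Erd\H{o}s and Gallai~\cite{EG}; Dirac~\cite{Dir}]\label{thm:classical}
\noindent\begin{enumerate}[(a)]
\item A graph on $m\ge1$ vertices with no cycle of length at least $5$ has at most $2(m-1)$ edges.
\item Every path in a $2$-connected graph $H$ has length at most $c(H)^2$.
\end{enumerate}
\end{theorem}

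We can now state the two main lemmas. The first says that, when the toughness is large, the minimum length of a packing can be increased at almost no cost.

\begin{lemma}\label{lem:large}
Let $q\ge16$ be an integer, let $G$ be $q^4$-tough, and let $L\ge4q^3$. Then
$$c(G)\ge\left(1-\frac4q\right)\mu(L)\qquad\text{or}\qquad\mu\left(\frac{3L}{2}\right)\ge\left(1-\frac8q\right)\mu(L).$$
\end{lemma}

The second needs much less toughness, but loses a constant factor.

\begin{lemma}\label{lem:small}
For every $t\in(4,5]$ there are $K\ge1$ and $\xi>0$ such that every $t$-tough graph satisfies
$$\mu(L)\le K\bigl(L+\mu((1+\xi)L)\bigr)\qquad\text{for all }L\ge5.$$
\end{lemma}

\section{Links between cycles}\label{sec:links}

We begin with Lemma~\ref{lem:large}. We choose a packing that is optimal for a weight function penalising short cycles. If it had many short cycles, then one simultaneous rerouting along several links would improve it.

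\begin{proof}[Proof of Lemma~\ref{lem:large}]
Put $\delta:=4/q$ and $\mu:=\mu(L)$. Call a cycle \emph{short} if its length is less than $3L/2$. Give a cycle $C$ the weight $(1-\delta)|C|$ if it is short, and the weight $|C|$ otherwise. Let $\cC$ be an $L$-packing of maximum total weight. Its weight is at least $(1-\delta)\mu$, and its total length is at most $\mu$.

If $|\cC|\le1$, then $c(G)\ge(1-\delta)\mu$ and we are done. Let $N$ be the number of short cycles in $\cC$. If $\frac32LN\le\delta\mu$, then the other cycles of $\cC$ have total length at least $(1-2\delta)\mu$, and we are done again. We may therefore assume that $|\cC|\ge2$ and
\begin{equation}\label{eq:many}
\frac{\mu}{L}<\frac{3N}{2\delta}=\frac{3qN}{8}.
\end{equation}
We shall contradict the choice of $\cC$.

Apply Lemma~\ref{lem:links}(b) to the short cycles of $\cC$, with $t=q^4$. Here $\tau\ge\frac12\min\{t,L\}\ge2q^3$. So there is a family of at least $q^3N/2$ disjoint links, each with an end on a short cycle.

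View each $C\in\cC$ as a circle of length $|C|$ with the vertices at the integer points. Put $m_C:=\lfloor|C|/L\rfloor$, and cut the circle into $qm_C$ half-open intervals of equal length, which we call \emph{cells}. Since $L\le|C|/m_C<2L$, the length of a cell is at least $L/q$ and less than $2L/q$. Number the cells of $C$ in cyclic order. Independently for each $C$, choose a residue modulo $q$ uniformly at random, and \emph{select} the $m_C$ cells whose numbers have this residue. A short cycle has exactly one selected cell.

Let $\Gamma$ be the multigraph whose vertices are the selected cells and whose edges are those links of our family that have both ends in selected cells. It has no loops.

\paragraph*{Claim.} The residues can be chosen so that $\Gamma$ contains a cycle.
\begin{proof}[Proof of the claim]
The ends of a link lie on different cycles, so the link becomes an edge of $\Gamma$ with probability $1/q^2$. Hence, for some choice, $\Gamma$ has at least $qN/2$ edges. It has $\sum_Cm_C\le\mu/L$ vertices, which is less than $qN/2$ by~\eqref{eq:many}.
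\end{proof}

Fix a cycle of $\Gamma$, consisting of $k\ge2$ cells and $k$ links. Each of these cells contains the ends of exactly two of these links, and the two ends are distinct because the links are disjoint. In each of the $k$ cells, delete the edges and the internal vertices of the subpath that joins the two ends inside the cell. Then add the $k$ links. Every vertex of the resulting graph has degree two, so we have a new family $\cC'$ of disjoint cycles. Call a cycle of $\cC$ \emph{affected} if it contains one of the $k$ cells. The unaffected cycles belong to $\cC'$, and we call the other cycles of $\cC'$ \emph{new}.

The deletions break the affected cycles into arcs. Each arc covers $q-1$ consecutive unselected cells, so its length is at least $(1-1/q)L$. A new cycle contains a link, and hence also the arcs at both ends of that link. These two arcs are different, as they come from different cycles of $\cC$. Every new cycle therefore has length at least $2(1-1/q)L\ge3L/2$. Thus $\cC'$ is an $L$-packing and no new cycle is short.

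Let $\Lambda$ be the total length of the affected cycles. Each deleted subpath has length less than $2L/q$, so the new cycles have total weight greater than $\Lambda-2kL/q$. On the other hand, each of the $k$ links has an end on a short cycle, so at least $k/2$ of the $k$ cells lie on short cycles. These short cycles are distinct, since each has only one selected cell. The affected cycles therefore have total weight at most
$$\Lambda-\delta\cdot\frac k2\cdot L=\Lambda-\frac{2kL}{q}.$$
So $\cC'$ has larger weight than $\cC$, a contradiction.
\end{proof}

When the toughness is only slightly larger than $4$, there are too few links for two of them to land close together. Instead we use the longer of the two arcs between their ends, which retains half of the cycle.

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Put $\eta:=\min\{1/5,(t-4)/2\}$ and $\tau:=tL/(t+L)$. For all $L\ge5$ we have $2+\eta\le\tau<5$. There is also a constant $L_0\ge5$, depending only on $t$, such that $\tau\ge4+\eta$ whenever $L\ge L_0$. Define
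$$(j,L'):=\begin{cases}(2,\,L+1)&\text{if }L<L_0,\\ (3,\,4L/3)&\text{if }L\ge L_0.\end{cases}$$
In both cases $\tau\ge2(j-1)+\eta$ and $(1+\xi)L\le L'\le3L/2$, where $\xi:=1/L_0$. We also fix the constants
$$B:=\lceil80/\eta\rceil,\qquad D:=\lceil80(4B+7)/\eta\rceil,$$
and put $y:=\mu(L')/L$.

Let $\cC$ be an $L$-packing of total length $\mu(L)$. Let $\cA$ consist of its cycles of length less than $L'$, and put $N:=|\cA|$. Then $|\cC\setminus\cA|\le y$ and $\mu(L)\le\frac32LN+yL$. It is therefore enough to show that $N=O(1+y)$, with a constant depending only on $t$.

Lemma~\ref{lem:links}(a) gives at least $(j-1+\eta/2)(N-1)$ disjoint links, with owners in $\cA$ that own at most five links each. In particular, there are at most $5N$ of these links. Call a cycle of $\cC$ a \emph{host} if it lies outside $\cA$ or contains more than $D$ ends of these links. Call it a \emph{guest} otherwise. The number $h$ of hosts satisfies
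\begin{equation}\label{eq:hosts}
h\le y+10N/D.
\end{equation}
Discard the at most $5h$ links owned by hosts. Every remaining link is owned by a guest.

On each host, list the ends of the remaining links in cyclic order. Split the list into consecutive groups of $B$ ends, of which the last may be smaller. The groups span disjoint subpaths of the hosts, which we call \emph{segments}. There are at most $5N/B+h$ segments. Let $\Gamma$ be the multigraph whose vertices are the guests and the segments, and whose edges are the remaining links. Guests have degree at most $D$, segments have degree at most $B$, and no two segments are adjacent.

Call a segment \emph{repeated} if it is joined to some guest by at least two edges.

\paragraph*{Claim~1.} At most $4h+4y$ segments are repeated.
\begin{proof}[Proof of Claim~1]
Suppose that $\rho$ segments are repeated. A guest owns all its links to hosts, so it is joined by multiple edges to at most two segments. We can therefore choose at least $\rho/2$ repeated segments and match them with distinct guests, each joined to its segment by two links.

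For each such pair, replace the part of the segment between the two links by these links and the longer arc of the guest between them. This turns the hosts into disjoint cycles. A host that receives $i$ guests becomes a cycle of length at least $iL/2$, which is at least $L'$ if $i\ge3$. At most $2h$ guests go to hosts that receive fewer than three. Hence $(\rho/2-2h)L/2\le\mu(L')=yL$, and the claim follows.
\end{proof}

Delete the repeated segments from $\Gamma$. Call a subgraph of the resulting multigraph \emph{useful} if it is a cycle through at least $j$ guests, or if it consists of two guests and $j$ parallel edges between them. Take a maximal family of disjoint useful subgraphs, and let $\Gamma'$ be obtained by deleting their vertices as well.

\paragraph*{Claim~2.} The chosen useful subgraphs contain at most $2y$ guests and at most $2y$ segments.
\begin{proof}[Proof of Claim~2]
A useful cycle through $i\ge j$ guests gives a cycle of $G$: use its links, the longer arc of each guest between the two link ends, and the subpath of each segment between the two link ends. This cycle has length at least $iL/2+2\ge L'$. For $j=2$ this covers all useful subgraphs. For $j=3$, two guests with three parallel edges give a cycle of length at least $4L/3=L'$ by Lemma~\ref{lem:three}.

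The cycles obtained in this way are disjoint. They form an $L'$-packing whose total length is at least $L/2$ times the number of guests involved, so this number is at most $2y$. No useful subgraph contains more segments than guests.
\end{proof}

\paragraph*{Claim~3.} $\Gamma'$ has at most $(j-1)|V(\Gamma')|$ edges.
\begin{proof}[Proof of Claim~3]
In $\Gamma'$ no two segments are adjacent and no segment is incident with parallel edges. So every cycle of $\Gamma'$ contains at least two guests. If $j=2$, it follows that $\Gamma'$ is a forest.

Let $j=3$. It suffices to show that every block of $\Gamma'$ with $m\ge2$ vertices has at most $2(m-1)$ edges. Suppose first that the block contains an edge between two guests. Then it contains no third guest, since that guest and the edge would lie on a common cycle, which would be useful. There are at most two edges between the two guests, and each segment of the block contributes at most two more. This gives at most $2(m-1)$ edges. Otherwise the block is simple and bipartite. A cycle of length at least $5$ in it would contain three guests, so Theorem~\ref{thm:classical}(a) applies.
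\end{proof}

We now count the links. Each one was discarded, or is incident with a repeated segment, or is incident with a chosen useful subgraph, or is an edge of $\Gamma'$. By the three claims,
$$\left(j-1+\frac\eta2\right)(N-1)\le5h+B(4h+4y)+2y(D+B)+(j-1)\left(N+\frac{5N}{B}+h\right).$$
Using $j\le3$ and~\eqref{eq:hosts}, we obtain
$$\frac{\eta N}{2}\le3+\frac{10N}{B}+\frac{10(4B+7)N}{D}+(10B+2D+7)y.$$
By the choice of $B$ and $D$, each of the two middle terms on the right is at most $\eta N/8$. Hence $N=O(1+y)$, as required.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:almost}}\label{sec:thm}

The first two parts of the theorem follow by iterating the lemmas just proved. The third part is a construction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Complete graphs on at least three vertices are Hamiltonian, so in (i) and (ii) we may assume that the given graph $G$ is not complete.

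\medskip\noindent(i) As $t\ge1$, the graph $G$ is $2$-connected and contains a cycle. This proves the statement if $t<16^4$, since then the exponent is negative. Otherwise, put $q:=\lfloor t^{1/4}\rfloor\ge16$ and $L_i:=4q^3(3/2)^i$ for $i\ge0$. Lemma~\ref{lem:start} gives $\mu(L_0)\ge(1-4/q)n$.

Let $i$ be the smallest index with $c(G)\ge(1-4/q)\mu(L_i)$. It exists because $\mu(L_i)=0$ for large $i$. At all earlier indices the second alternative of Lemma~\ref{lem:large} holds, so
$$\mu(L_i)\ge\left(1-\frac4q\right)\left(1-\frac8q\right)^in>0.$$
In particular $L_i\le n$, and hence $i+1\le\log_{3/2}n$. Using $(1-4/q)^2\ge1-8/q$ and the inequality $1-x\ge4^{-x}$ for $0\le x\le1/2$, we get
$$c(G)\ge\left(1-\frac8q\right)^{i+1}n\ge4^{-(8/q)\log_{3/2}n}\,n\ge n^{1-28/q}.$$
Finally, $q\ge\frac{16}{17}t^{1/4}$, so $28/q\le30/t^{1/4}$.

\medskip\noindent(ii) We may assume that $t\le5$. Let $K$ and $\xi$ be given by Lemma~\ref{lem:small}, and put $L_i:=5(1+\xi)^i$. By Lemma~\ref{lem:start} we have $\mu(5)\ge n/5$, so $c(G)\ge5$. Let $s$ be the smallest index with $L_s>c(G)$. Then $\mu(L_s)=0$ and $s=O(\log c(G))$. Applying Lemma~\ref{lem:small} to $L_0,\dots,L_{s-1}$ gives
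$$\frac n5\le\mu(L_0)\le\sum_{i=0}^{s-1}K^{i+1}L_i\le sK^sc(G)\le c(G)^{O(1)},$$
where the implied constants depend only on $t$.

\medskip\noindent(iii) For $d\ge1$, take two copies of the complete binary tree of depth $d$. Join the two copies of each leaf by two parallel edges, which we call \emph{rungs}. The resulting multigraph $H$ is $2$-connected and has maximum degree three. Double trees of this kind are the classical examples of $2$-connected graphs of bounded degree with short cycles; see~\cite{BE}. Let $G$ be obtained from the line graph of $H$ by adding two vertices adjacent to all other vertices. Then $G$ has $n\ge2^d$ vertices.

\paragraph*{Claim~1.} We have $c(G)=O(d^2)$.
\begin{proof}[Proof of Claim~1]
The two copies of a tree edge form an edge cut of $H$, so a cycle contains both or neither. Hence a cycle of $H$ that contains a tree edge consists of a path between two leaves, the copy of this path, and two rungs. Its length is at most $4d+2$. By Theorem~\ref{thm:classical}(b), applied to the underlying simple graph, every path of $H$ has length $O(d^2)$.

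Let $e_1,\dots,e_m$ be a path in the line graph, and let $x_i$ be a common end of $e_i$ and $e_{i+1}$. Since $H$ has maximum degree three, $x_i=x_k$ implies $|i-k|\le1$. Removing repetitions from $x_1,\dots,x_{m-1}$ thus leaves a path of $H$ with at least $(m-1)/2$ vertices. So $m=O(d^2)$. Every cycle of $G$ is covered by the two added vertices and at most two paths of the line graph.
\end{proof}

\paragraph*{Claim~2.} The graph $G$ is $\frac32$-tough.
\begin{proof}[Proof of Claim~2]
A set that disconnects $G$ consists of the two added vertices and a set $S\subseteq E(H)$. The components it leaves correspond to the components of $H-S$ that contain an edge. We must show that there are at most $\frac23(|S|+2)$ of them.

Deleting the tree edges of $S$ splits the two trees into subtrees, which we call \emph{pieces}. The pieces inherit the structure of two rooted trees. Every vertex of $H$ has two downward edges, namely the edges to its children or its two rungs. So exactly $k+1$ downward edges leave a piece with $k$ vertices, and each of them is a rung or leads to a child piece. Call a piece \emph{bad} if it has at least two vertices and is incident with no rung. A bad piece has at least three children. Therefore the number of childless pieces is at least twice the number of bad pieces.

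Give each piece a charge of $2/3$. For each rung in $S$, give a further $1/3$ to each of the two pieces at its ends. The total charge is $\frac23(|S|+2)$. Now take $1/6$ from every childless piece and use this to give $1/3$ to every bad piece. Every piece keeps a charge of at least $1/2$.

It remains to check that each component of $H-S$ with an edge has charge at least $1$. This is clear if it consists of at least two pieces. Otherwise it is a single piece with at least two vertices, and all rungs incident with it lie in $S$. If it is bad, its charge is $2/3+1/3$. If it is not bad and has a child, then it is incident with a rung and its charge is at least $2/3+1/3$. If it is childless, then it is incident with at least three rungs and its charge is at least $2/3+1-1/6$.
\end{proof}

Since $d\le\log_2n$, the two claims prove (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:almost}]
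Apply Theorem~\ref{thm:main}(i) with $t=(30\varepsilon^{-1}\ln n)^4$. It gives a cycle of length at least
$$n\cdot n^{-\varepsilon/\ln n}=e^{-\varepsilon}n\ge(1-\varepsilon)n.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBHV} D.~Bauer, H.~J.~Broersma, J.~van den Heuvel and H.~J.~Veldman. Long cycles in graphs with prescribed toughness and minimum degree. \emph{Discrete Math.} 141 (1995), 1--10.

\bibitem{BBS} D.~Bauer, H.~J.~Broersma and E.~Schmeichel. Toughness in graphs -- a survey. \emph{Graphs Combin.} 22 (2006), 1--35.

\bibitem{BBV} D.~Bauer, H.~J.~Broersma and H.~J.~Veldman. Not every 2-tough graph is Hamiltonian. \emph{Discrete Appl. Math.} 99 (2000), 317--321.

\bibitem{BE} J.~A.~Bondy and R.~C.~Entringer. Longest cycles in 2-connected graphs with prescribed maximum degree. \emph{Canad. J. Math.} 32 (1980), 1325--1332.

\bibitem{BHJV} H.~J.~Broersma, J.~van den Heuvel, H.~A.~Jung and H.~J.~Veldman. Long paths and cycles in tough graphs. \emph{Graphs Combin.} 9 (1993), 3--17.

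\bibitem{BCPS} M.~Buci\'c, M.~Christoph, A.~Pokrovskiy and R.~Steiner. Towards the Lov\'asz conjecture via sublinear expanders. arXiv:2606.09742, 2026.

\bibitem{CGGGLS} M.~Chudnovsky, J.~Geelen, B.~Gerards, L.~Goddyn, M.~Lohman and P.~Seymour. Packing non-zero $A$-paths in group-labelled graphs. \emph{Combinatorica} 26 (2006), 521--532.

\bibitem{Chv} V.~Chv\'atal. Tough graphs and Hamiltonian circuits. \emph{Discrete Math.} 5 (1973), 215--228.

\bibitem{Dir} G.~A.~Dirac. Some theorems on abstract graphs. \emph{Proc. London Math. Soc.} (3) 2 (1952), 69--81.

\bibitem{EZ} M.~N.~Ellingham and X.~Zha. Toughness, trees, and walks. \emph{J. Graph Theory} 33 (2000), 125--137.

\bibitem{EJKS} H.~Enomoto, B.~Jackson, P.~Katerinis and A.~Saito. Toughness and the existence of $k$-factors. \emph{J. Graph Theory} 9 (1985), 87--95.

\bibitem{EG} P.~Erd\H{o}s and T.~Gallai. On maximal paths and circuits of graphs. \emph{Acta Math. Acad. Sci. Hungar.} 10 (1959), 337--356.

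\bibitem{MZ} J.~Ma and Z.~Zhao. Linear circumference in vertex-transitive graphs. arXiv:2610.02053, 2026.

\bibitem{Mad} W.~Mader. \"Uber die Maximalzahl kreuzungsfreier $H$-Wege. \emph{Arch. Math.} 31 (1978), 387--402.

\bibitem{NSTW} S.~Norin, R.~Steiner, S.~Thomass\'e and P.~Wollan. Small hitting sets for longest paths and cycles. arXiv preprint, May 2025.

\bibitem{SV} L.~Segal and J.~Verstraete. Logarithmic circumference in tough graphs. arXiv:2609.16083, 2026.

\end{thebibliography}
\end{document}
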